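# A one-sided endpoint pressure criterion for the three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-energy solution of the Navier–Stokes equations in $\mathbb R^3$ cannot blow up while its pressure stays bounded in the critical space $L^{3/2}$. No smallness is required, and it suffices to control the negative part of the pressure.

## 1. Introduction

We consider
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad p=R_iR_j(u_iu_j)$$
in $\mathbb R^3$, where the $R_i$ are the Riesz transforms. Write $p_\pm=\max(\pm p,0)$.

A solution is *strong* on an interval $I$ if $u\in C^\infty(I;H^k)$ for all $k$. Classically, $H^1$ data generate a solution that is strong for small positive times, and a bounded strong solution on $[0,T)$ extends past $T$.

The problem is whether the scale-invariant bound $p\in L^\infty_tL^{3/2}_x$ prevents blow-up.

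### Best previous results

*Velocity.* Escauriaza, Seregin and Šverák [ESS] proved regularity when $u\in L^\infty_tL^3_x$, and Dong and Du [DD] treated higher dimensions. The space $L^3$ was enlarged to $L^{3,q}$, $q<\infty$, by Phuc [P], and to non-endpoint critical Besov spaces by Gallagher, Koch and Planchon [GKP]. Seregin [S] and Albritton [A] showed that the $L^3$ and Besov norms tend to infinity at blow-up. Tao [T] obtained a rate.

*Two-sided pressure bounds.* Following Chae and Lee [CL], Berselli and Galdi [BG] proved regularity when $p\in L^r_tL^s_x$, with $2/r+3/s=2$ and $s>3/2$. At $s=3/2$ these methods require smallness, as do their weak-Lebesgue variants (see [JWW]). For large weak-type norms, Barker and Wang [BW] bounded the dimension of the singular set.

*One-sided pressure bounds.* Seregin and Šverák [SS] proved regularity when $p$ is bounded below. More generally, they allow $p\ge -g$ if the potentials $\int_{B(x,R)}g(y,t)|x-y|^{-1}dy$ are uniformly bounded and left-continuous in time. A bound in $L^\infty_tL^{3/2}_x$ gives neither property, because $|y|^{-1}\notin L^3_{\rm loc}$ and $g$ may concentrate as $t\uparrow T$.

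To my knowledge, the large endpoint case has remained open even for two-sided bounds. This account of the literature is from memory.

### New results

Put $\|h\|_{\mathcal M}=\sup_{x,r}r^{-1}\int_{B(x,r)}|h|$, so that $\|h\|_{\mathcal M}\le C\|h\|_{L^{3/2,\infty}}$.

**Theorem 1.** *For every $M<\infty$ and $q\in[1,\infty)$ there is $\varepsilon_*>0$ with the following property. Let $u$ be strong on $[0,T)$, $T<\infty$. Suppose that for almost every $t$ there are $g_t,h_t\ge0$ with*
$$p(\cdot,t)\ge-g_t-h_t,\qquad \|g_t\|_{L^{3/2,q}}\le M,\qquad \|h_t\|_{\mathcal M}\le\varepsilon_*. \tag{1.1}$$
*Then $u$ is bounded and extends past $T$. In particular, at a finite blow-up time $T$,*
$$\limsup_{t\uparrow T}\int_{\mathbb R^3}p_-(x,t)^{3/2}\,dx=\infty .$$

**Corollary 2.** *Let $u$ be a Leray–Hopf solution on $[0,T]$ with $p_-\in L^\infty(0,T;L^{3/2,q})$, $q<\infty$. Suppose that $u(0)\in H^1$, or that the energy inequality holds from almost every initial time. Then $u$ is smooth on $\mathbb R^3\times(0,T]$. In the first case it is the only Leray–Hopf solution with its data.*

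Since $\|p\|_{L^{3/2,q}}\le C\|u\|_{L^{3,2q}}^2$, Theorem 1 contains the whole-space blow-up criteria of [ESS] and [P]. By Sobolev's inequality it also covers the endpoint $\nabla p\in L^\infty_tL^1_x$. It contains the criterion $p\ge-K$ as well, because the weak $(1,1)$ estimate gives $\int\min(p_-,K)^{3/2}\le CK^{1/2}\|u\|_2^2$. Section 6 shows that, at a fixed time, $\|p\|_{3/2}$ controls none of the velocity norms listed above.

I do not claim a full limit, a rate, or the most general form of the criterion in [SS].

### Method

The key idea of [DD] is to prove a priori estimates for the smooth solution before the first singular time, by rescaling at the maximum of a scale-invariant quantity (Schoen's trick). These estimates pass to a blow-up limit, to which the backward uniqueness theorem of [ESS] applies.

Here no critical bound on the velocity is given, so we maximize the scaled kinetic energy over centres, radii and times. A variant of an identity from [SS] gives a nearly maximizing scale at which the velocity points almost radially. An almost radial divergence-free field must oscillate rapidly, and it then dissipates too fast to be nearly maximizing. This yields a critical Morrey bound. The same mechanism shows that the velocity can concentrate only where $p_-$ does, which supplies the hypotheses for backward uniqueness.

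## 2. An almost monotone quantity

Let
$$k_r(y)=\frac r{r^2+|y|^2},\qquad \phi=k_1,\qquad \|v\|_\phi^2=\int|v|^2\phi .$$
For a strong solution, define the following functions of $(x,r,t)$:
$$F=k_r*|u|^2,\qquad \Pi=k_r*p,\qquad m=k_r*p_-,$$
$$G=2r\int\frac{|(y-x)\times u(y,t)|^2}{(r^2+|y-x|^2)^2}\,dy .$$
All four are invariant under the Navier–Stokes scaling. We omit arguments that are fixed.

The kernel satisfies
$$\frac r\rho k_r\le k_\rho\le\frac\rho rk_r\quad(\rho\ge r),\qquad k_r(y+z)\ge\tfrac13k_r(y)\quad(|z|\le r). \tag{2.1}$$
For any field $v$,
$$\int_{|y|<r}|v|^2\le2r\,(k_r*|v|^2)(0),\qquad \int_{|y|>r}|v|^2\phi\le\frac2r(k_r*|v|^2)(0). \tag{2.2}$$
The energy identity and Hardy's inequality give
$$F(x,r,t)\le\min\{r^{-1}\|u(0)\|_2^2,\ 4r\|\nabla u(t)\|_2^2\}. \tag{2.3}$$

**Definition.** Let $A\ge1$. We call $u$ *$(A,\ell)$-bounded at time $t$* if it is strong on $[t-\ell^2,t]$ and $F\le A$ on $\mathbb R^3\times(0,\ell]\times[t-\ell^2,t]$.

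**Lemma 3.** *The function $W=F+\Pi$ satisfies $r\partial_rW=G+2\Pi$.*

*Proof.* We may take $x=0$ and $r=1$. Test $\partial_i\partial_j(u_iu_j+p\delta_{ij})=0$ with $\frac12\log(1+|y|^2)$, whose Hessian is $\phi I-2\phi^2y\otimes y$. This is legitimate: since $|u|^2,p\in L^2$, cutting off at radius $R$ produces an error $O(R^{-1/2}\log R)$. With $\psi=2|y|^2\phi^2$, we obtain
$$\int\big[|u|^2\phi-2(y\cdot u)^2\phi^2+p(3\phi-\psi)\big]=0 .$$
Also $\partial_rk_r|_{r=1}=\psi-\phi$, so $\partial_rW=\int(|u|^2+p)(\psi-\phi)$. Adding the two identities proves the lemma. ∎

**Lemma 4 (choice of scale).** *Let $u$ be $(A,\ell)$-bounded at $t$, and fix $x$. Let $r,S>0$ satisfy $e^Sr\le\ell/\sqrt A$. Put*
$$J=m(r)+2\int_r^{e^Sr}m(\rho)\frac{d\rho}\rho,\qquad \gamma=\frac{A+1-F(r)+J}{S}.$$
*Then there is $\rho\in[r,e^Sr]$ with*
$$G(\rho)\le\gamma,\qquad F(\rho)\ge F(r)-J-\gamma .$$

*Proof.* Lemma 3 gives $(\rho^{-2}W)'=\rho^{-3}(G-2F)\ge-2\rho^{-3}F$. By Cauchy–Schwarz, $W(\rho)=O(\rho^{1/2})$ as $\rho\to\infty$. By (2.1), $F(\sigma)\le A\max(1,\sigma/\ell)$. Hence, for $\rho\le\ell/\sqrt A$,
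$$W(\rho)\le2\rho^2\int_\rho^\infty F(\sigma)\frac{d\sigma}{\sigma^3}\le A\Big(1+\frac{\rho^2}{\ell^2}\Big)\le A+1 .$$
Since $\Pi_-\le m$, Lemma 3 also gives, for $r\le R\le e^Sr$,
$$W(R)\ge F(r)-J+\int_r^R(G+2\Pi_+)\frac{d\rho}\rho. \tag{2.4}$$
Taking $R=e^Sr$, we find $\rho$ with $G(\rho)+2\Pi_+(\rho)\le\gamma$. Then (2.4) with $R=\rho$ gives $F(\rho)=W(\rho)-\Pi(\rho)\ge F(r)-J-\gamma$. ∎

## 3. Almost radial flows dissipate

In this section $C,C_1,C_2,C_3$ are absolute constants, and $C_L$ depends only on $L$.

**Lemma 5.** *Let $L\ge2$. Let $v,w$ be smooth fields with $\operatorname{div}w=0$. Suppose $(k_r*|v|^2)(0)\le A$ and $(k_r*|w|^2)(0)\le A$ for all $r\le L$. Put $G_w=2\int|y\times w|^2\phi^2$. Then*
$$\Big|\int v\cdot w\,\phi\Big|\le CAL^{-1/2}+C_LG_w^{1/2}\big(\|v\|_\phi+\|\nabla v\|_\phi\big).$$

*Proof.* Let $\Omega=\{1/L<|y|<L\}$ and $V=\phi v\mathbf 1_\Omega$. By (2.2), the complement of $\Omega$ contributes at most $4A/L$. It remains to estimate $\int V\cdot w$.

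In polar coordinates $y=\rho\theta$, define
$$\zeta(\rho\theta)=-\int_\rho^\infty V(\sigma\theta)\cdot\theta\,d\sigma .$$
Let $\kappa(\rho)$ equal $0$ for $\rho\le1/(2L)$, equal $1$ for $\rho\ge1/L$, and be affine in between. Then $\kappa\zeta$ is Lipschitz with compact support, so $\int w\cdot\nabla(\kappa\zeta)=0$. Moreover,
$$V-\nabla(\kappa\zeta)=Z-\kappa'\zeta\,\theta,\qquad Z=V-(V\cdot\theta)\theta-\kappa\rho^{-1}\nabla_{S^2}\zeta .$$

The field $Z$ is orthogonal to $\theta$ and supported in $\{1/(2L)\le|y|\le L\}$. Since
$$|\nabla_{S^2}\zeta(\rho\theta)|\le\int_{1/L}^L\big(|v|+\sigma|\nabla v|\big)(\sigma\theta)\,d\sigma,$$
we have $\|Z\|_2\le C_L(\|v\|_\phi+\|\nabla v\|_\phi)$. The inequality $|w\cdot Z|\le|\theta\times w||Z|$ gives $|\int w\cdot Z|\le C_LG_w^{1/2}\|Z\|_2$.

Finally, Cauchy–Schwarz gives $\int_{S^2}|\zeta(\rho\theta)|^2d\theta\le L\|v\|_\phi^2\le LA$. Since $|\kappa'|\le2L$ and $\kappa'$ vanishes for $\rho>1/L$, it follows that $\|\kappa'\zeta\|_2^2\le CA$. By (2.2), $\int_{|y|<1/L}|w|^2\le2A/L$. Thus $\int|w||\kappa'\zeta|\le CAL^{-1/2}$. ∎

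For a strong solution and $A\ge1$, write
$$f(t)=F(0,1,t),\qquad N(t)=\big(A+\|\nabla u(t)\|_\phi^2\big)^{1/2}.$$

**Lemma 6.** *At any time when $F\le A$ for all centres and all radii $r\le1$,*
$$\big\||u|^2\big\|_\phi+\|p\|_\phi\le CA^{1/2}N,\qquad f'+N^2\le C_1A^2. \tag{3.1}$$
*If $u$ is $(A,L)$-bounded at time $0$, with $L\ge2$, then for $0<\tau\le1$,*
$$f(0)\le C_2\Big[A^2\tau+\frac A{\sqrt L}+A^{1/2}N(-\tau)\int_{-\tau}^0N\,dt\Big]+C_L\,G(0,1,0)^{1/2}N(-\tau). \tag{3.2}$$

*Proof.* We use Hedberg's pointwise argument. Let $|\nabla u|^*$ be the Hardy–Littlewood maximal function of $|\nabla u|$. Comparing $u(x)$ with its mean on $B(x,\rho)$ gives
$$|u(x)|\le C\rho|\nabla u|^*(x)+A^{1/2}/\rho\qquad(0<\rho\le1).$$
If $|u(x)|\ge2A^{1/2}$, choose $\rho=2A^{1/2}/|u(x)|$. In all cases we obtain
$$|u|^2\le CA^{1/2}\big(|\nabla u|^*+|u|\big).$$
The function $\phi$ is a Muckenhoupt $A_2$ weight on $\mathbb R^3$. The maximal operator and the Riesz transforms are therefore bounded on $L^2(\phi\,dy)$ [St, Ch. V]. This proves the first estimate in (3.1).

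Since $|\nabla\phi|+|\Delta\phi|\le C\phi$, the local energy identity gives
$$f'+2\|\nabla u\|_\phi^2=\int|u|^2\Delta\phi+\int(|u|^2+2p)\,u\cdot\nabla\phi\le CA+CAN.$$
Young's inequality yields the second estimate.

For (3.2), put $v=u(-\tau)$ and $w=u(0)$. By (3.1),
$$f(0)\le C_1A^2\tau+\int v\cdot w\,\phi+\int(v-w)\cdot v\,\phi .$$
Lemma 5 bounds the first integral. For the second, test $\partial_tu=\operatorname{div}(\nabla u-u\otimes u-pI)$ with the time-independent field $\phi v$. The tensor in parentheses has $L^2(\phi\,dy)$ norm at most $CA^{1/2}N(t)$, and $|\nabla(\phi v)|\le\phi(|v|+|\nabla v|)$. Hence
$$\Big|\int(v-w)\cdot v\,\phi\Big|\le CA^{1/2}N(-\tau)\int_{-\tau}^0N\,dt .\qquad∎$$

We use (3.2) in two regimes. In the first, it is essential that $\eta_0$ does not depend on $K$.

**Lemma 7.**

(a) *There are absolute constants $\eta_0\in(0,1]$ and $L_0\ge2$, and for each $K\ge1$ a number $A_0(K)$, with the following property. If $A\ge A_0(K)$ and $u$ is $(A,L_0r)$-bounded at $t$, then*
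$$F(x,r,t)\ge A-K\quad\Longrightarrow\quad G(x,r,t)\ge\eta_0 .$$

(b) *For $A\ge1$ and $\delta>0$ there are $\eta>0$ and $L\ge2$ with the following property. If $u$ is $(A,Lr)$-bounded at $t$, then*
$$G(x,r,t)\le\eta\quad\Longrightarrow\quad F(x,r,t)\le\delta .$$

*Proof.* Normalize $(x,r,t)=(0,1,0)$.

(a) Fix $L_0\ge2$ with $C_2L_0^{-1/2}\le1/4$. Assume $A\ge K$, and put $\tau_0=K/A^2\le1$ and $C_3=1+C_1$. Since $f(-\tau_0)-f(0)\le K$, (3.1) gives
$$\int_{-\tau_0}^0N^2\,dt\le C_3K .$$
Thus there is $\tau\in(0,\tau_0]$ with $N(-\tau)\le C_3^{1/2}A$. Cauchy–Schwarz gives $\int_{-\tau}^0N\le C_3^{1/2}K/A$. Substituting in (3.2),
$$A-K\le C_2K+\tfrac14A+C_2C_3KA^{1/2}+C_{L_0}C_3^{1/2}G^{1/2}A .$$
For $A$ sufficiently large in terms of $K$, we have $K+C_2K+C_2C_3KA^{1/2}\le A/4$. Then $G^{1/2}\ge(2C_{L_0}C_3^{1/2})^{-1}$, which is an absolute constant.

(b) By (3.1), $\int_{-1}^0N^2\le B:=A+C_1A^2$. Choose $\tau_1\in(0,1]$, $L\ge2$ and $\beta>0$ so that each of
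$$C_2A^2\tau_1,\qquad C_2AL^{-1/2},\qquad C_2A^{1/2}\beta$$
is at most $\delta/4$. Choose $\tau_2\in(0,\tau_1/2)$ with $\beta\log\frac{\tau_1}{2\tau_2}>4B$.

Let $H(\tau)=\int_{-\tau}^0N$. If $HH'>\beta$ throughout $[\tau_2,\tau_1]$, then $H(\tau)^2\ge\beta\tau$ on $[2\tau_2,\tau_1]$. This contradicts Hardy's inequality $\int_0^1H^2\tau^{-2}d\tau\le4B$.

Hence $H(\tau)N(-\tau)\le\beta$ for some $\tau\in[\tau_2,\tau_1]$. Since $N\ge1$, we have $H(\tau)\ge\tau_2$, so $N(-\tau)\le\beta/\tau_2$. Now (3.2) gives
$$f(0)\le\tfrac34\delta+C_LG^{1/2}\beta/\tau_2,$$
and it suffices to take $\eta$ small. ∎

## 4. Two a priori estimates

Set $\varepsilon_0=\eta_0/4$. The first estimate gives a critical bound on the velocity, even when the potential of $p_-$ diverges logarithmically.

**Theorem 8.** *Let $u$ be strong on $[0,T)$, $T<\infty$, and let $\Lambda\ge0$. Suppose that*
$$\int_r^Rm(x,\rho,t)\frac{d\rho}\rho\le\Lambda+\varepsilon_0\log\frac Rr \tag{4.1}$$
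*for all $x$, $t$ and $0<r<R$. Then there is $\ell>0$ such that*
$$F\le A_*\quad\text{on }\mathbb R^3\times(0,\ell]\times[0,T),$$
*where $A_*$ depends only on $\Lambda$.*

*Proof.* Put
$$S=\frac{8\Lambda+9}{\eta_0},\qquad K=4\Lambda+4+S,\qquad A_*=\max\{A_0(K),L_0^2\}.$$

*Step 1: an improvement at small scales.* We claim that if $A\ge A_*$ and $u$ is $(A,\ell)$-bounded at $t$, then
$$F(x,r,t)<A-1\qquad\text{for all }x\text{ and all }r\le e^{-S}\ell/\sqrt A. \tag{4.2}$$
By (2.1) and (4.1), $m(r)\le2\int_r^{2r}m\,d\rho/\rho\le2\Lambda+2$. Thus in Lemma 4 we have $J\le4\Lambda+2+\eta_0S/2$. If $F(x,r,t)\ge A-1$, then
$$\gamma\le\frac{4\Lambda+4}S+\frac{\eta_0}2<\eta_0 .$$
Lemma 4 gives $\rho\le\ell/\sqrt A\le\ell/L_0$ with $G(\rho)<\eta_0$ and $F(\rho)\ge A-K$. This contradicts Lemma 7(a).

*Step 2: $F$ is bounded.* For $t_1<T$, let $A$ be the supremum of $F$ over all centres, all radii and all $t\le t_1$. It is finite by (2.3). Suppose $A\to\infty$ as $t_1\uparrow T$, and choose $(x,r,t)$ with $t\le t_1$ and $F(x,r,t)\ge A-1$.

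For large $A$, (2.3) forces $t\ge T/2$ and $r\le\|u(0)\|_2^2/(A-1)$. So $u$ is $(A,\ell)$-bounded at $t$ with $\ell=\sqrt{T/2}$, and eventually $r\le e^{-S}\ell/\sqrt A$. This contradicts (4.2).

*Step 3: the bound at small scales is universal.* Let
$$A_\infty=\limsup_{r\to0}\ \sup_{x,\ t<T}F(x,r,t)<\infty .$$
Suppose $A_\infty\ge A_*$, and put $A=A_\infty+\frac12$. For some $\ell>0$, the solution is $(A,\ell)$-bounded at every $t\in[T/2,T)$. By (4.2), $F<A_\infty-\frac12$ at these times for all sufficiently small $r$, uniformly in $x$ and $t$. For $t\le T/2$, (2.3) shows that $F\to0$ uniformly as $r\to0$. This contradicts the definition of $A_\infty$. Hence $A_\infty<A_*$. ∎

The second estimate says that the velocity concentrates only where $p_-$ does.

**Proposition 9.** *For $A\ge1$ and $\delta\in(0,1)$ there is $\alpha=\alpha(A,\delta)>0$ with the following property. If $u$ is $(A,\ell)$-bounded at $t$ and $r\le\alpha\ell$, then*
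$$m(x,r,t)\le\alpha\quad\Longrightarrow\quad F(x,r,t)\le\delta .$$

*Proof.* Take $\eta,L$ from Lemma 7(b) for $(A,\delta/3)$, with $\eta\le\delta/3$. Put
$$S=(A+1)/\eta,\qquad \alpha=e^{-S}\min\{\delta/6,\ 1/L,\ A^{-1/2}\}.$$
By (2.1), the quantities in Lemma 4 satisfy $J\le2e^Sm(r)\le\delta/3$ and $\gamma\le\eta$. The radius $\rho$ from that lemma satisfies $L\rho\le\ell$ and $G(\rho)\le\eta$, so $F(\rho)\le\delta/3$. Therefore $F(r)\le F(\rho)+J+\gamma\le\delta$. ∎

## 5. Proof of Theorem 1

### 5.1. Quoted results

Write $Q_r=B(0,r)\times(-r^2,0)$. A *suitable weak solution* is a distributional solution $(U,P)$ that satisfies the local energy inequality, with $U\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $P\in L^{3/2}$ locally.

**(E) Small-norm regularity.** For every $B$ there are $\epsilon,\vartheta>0$ with the following property. If a suitable weak solution in $Q_1$ satisfies $\int_{Q_1}|P|^{3/2}\le B$ and $\int_{Q_1}|U|^3\le\epsilon$, then each $\nabla^jU$, $j\ge0$, is continuous on $\overline{Q_\vartheta}$ and bounded there by $C(j,B)$.

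When both integrals are small, this is the Caffarelli–Kohn–Nirenberg criterion in the form [ESS, Lemma 2.2]. The stated version follows by applying it at a small scale $\sigma$, using the standard pressure estimate
$$\sigma^{-2}\int_{Q_\sigma}|P|^{3/2}\le C\sigma^{-2}\int_{Q_1}|U|^3+C\sigma\int_{Q_1}|P|^{3/2}.$$

**(P) Partial regularity** [CKN, Se]. A suitable weak solution is locally bounded, together with all its spatial derivatives, outside a relatively closed set of zero one-dimensional parabolic Hausdorff measure.

In the next two statements, $\omega$ is a vector function such that $\omega,\nabla\omega,\nabla^2\omega,\partial_s\omega$ are bounded and
$$|\partial_s\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|). \tag{5.1}$$

**(B) Backward uniqueness** [ESS, Theorem 5.1]. If this holds on $\{y_3>R\}\times(s_1,s_0)$ and $\omega(\cdot,s_0)=0$, then $\omega\equiv0$ there.

**(U) Unique continuation** [ESS, Theorem 4.1]. If this holds on $B(y_0,R)\times(s_1,s_0)$ and $\omega$ vanishes near $(y_0,s_0)$, then $\omega(\cdot,s_0)=0$ on $B(y_0,R)$.

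### 5.2. Consequences of the pressure bound

On $\mathbb R^3\times(0,\infty)$, let $d\mu=r^{-4}dx\,dr$. This measure is invariant under translations and dilations. In particular, all *boxes* $B(x,r)\times(r,2r)$ have the same positive measure. By (2.1), for $g\ge0$,
$$(k_{r'}*g)(x')\ge\tfrac16(k_r*g)(x)\qquad\text{for }(x',r')\in B(x,r)\times(r,2r). \tag{5.2}$$

Set $a=\max(q,7)$.

**Lemma 10.** *Suppose (1.1) holds with $\varepsilon_*\le\varepsilon_0/16$. Then (4.1) holds with $\Lambda=\Lambda(M,q)$. Moreover, for every $t<T$,*
$$\mu\{m(\cdot,\cdot,t)>\lambda\}\le(C_qM/\lambda)^a\qquad\text{whenever }\lambda\ge16\varepsilon_*. \tag{5.3}$$

*Proof.* We have $\|k_r\|_b=C_br^{3/b-1}$ for $b>3/2$. Since $a>6$, Young's inequality bounds $r^{-3/a}\|k_r*g\|_a$ both by $Cr^{-1}\|g\|_1$ and by $Cr^{1/2}\|g\|_2$. It is therefore at most $Cr^{-1}\mathcal K(r^{3/2},g)$, where $\mathcal K$ is Peetre's functional for the pair $(L^1,L^2)$.

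Since $(L^1,L^2)_{2/3,a}=L^{3/2,a}\supset L^{3/2,q}$, integration against $dr/r$ gives
$$\iint(k_r*g_t)^a\,d\mu\le(C_qM)^a. \tag{5.4}$$
By (2.1), $(k_r*g_t)(x)^a\le3^ar^{-3}\|k_r*g_t\|_a^a$. Hölder's inequality then gives
$$\int_r^R(k_\rho*g_t)(x)\frac{d\rho}\rho\le3C_qM\Big(\log\frac Rr\Big)^{1-1/a}\le\Lambda+\frac{\varepsilon_0}2\log\frac Rr .$$

Also $k_r\le r^{-1}\sum_{j\ge0}4^{1-j}\mathbf 1_{B(0,2^jr)}$, so $k_r*h_t\le8\varepsilon_*$. Hence $m\le k_r*g_t+8\varepsilon_*$. For almost every $t$, this proves (4.1), and (5.3) follows from (5.4) by Chebyshev's inequality after enlarging $C_q$. Since $m$ is continuous in $t$, Fatou's lemma extends both statements to every $t$. ∎

We will use the following observation twice.

**(S) Semicontinuity.** If $v_n\rightharpoonup v$ in $L^2_{\rm loc}$, then $k_r*|v|^2\le\liminf k_r*|v_n|^2$ pointwise. By Fatou's lemma, upper bounds on the $\mu$-measure of the sets $\{k_r*|v_n|^2>\delta\}$, within any fixed range of radii, pass to $v$.

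### 5.3. The blow-up argument

Suppose the theorem fails for some $M,q$. Then there are unbounded strong solutions $u^n$ on finite intervals $[0,T_n)$ that satisfy (1.1) with $\varepsilon_n$ in place of $\varepsilon_*$, where $\varepsilon_n\le\varepsilon_0/16$ and $\varepsilon_n\to0$.

**Step 1: singular points.** The energy bound gives $u^n\in L^3$ and $p^n\in L^{3/2}$ on $\mathbb R^3\times(0,T_n)$. Applying (E) at a fixed scale shows that $u^n$ is bounded near time $T_n$ outside a large ball. By compactness, there is $x_n$ such that $u^n$ is unbounded in every backward cylinder with vertex $(x_n,T_n)$.

The equation and the energy bound also show that $u^n(t)$ has a weak $L^2$ limit $u^n(T_n)$ as $t\uparrow T_n$. We use it to define $F^n$ at time $T_n$.

**Step 2: choice of scales.** Lemma 10 and Theorem 8 give a constant $A$, independent of $n$, and radii $\ell_n\le\sqrt{T_n/2}$ such that $F^n\le A$ for $r\le\ell_n$.

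Fix $\delta\in(0,1)$ and let $\alpha_\delta=\alpha(A,\delta)$. When $16\varepsilon_n\le\alpha_\delta$, Proposition 9 and (5.3) give
$$\mu\{(x,r):r<\alpha_\delta\ell_n,\ F^n(x,r,t)>\delta\}\le D_\delta:=(C_qM/\alpha_\delta)^a \tag{5.5}$$
for $T_n/2\le t<T_n$. By (S), both bounds also hold at $t=T_n$.

Let $d_n=\limsup_{r\to0}F^n(x_n,r,T_n)$. If $d_n>6\delta$, then (5.2) gives infinitely many disjoint boxes, at arbitrarily small radii, on which $F^n(\cdot,\cdot,T_n)>\delta$. For large $n$ this contradicts (5.5). Since $\delta$ is arbitrary, $d_n\to0$.

Choose $0<\lambda_n\le\ell_n/n$ with $F^n(x_n,\lambda_n,T_n)\le d_n+1/n$. For $n\ge2$ and $-4\le s\le0$, set
$$u_n(y,s)=\lambda_nu^n(x_n+\lambda_ny,\ T_n+\lambda_n^2s),$$
and let $p_n$ be the rescaled pressure. These solutions have the following properties:

- $u_n$ is unbounded in every $Q_r$.
- $\|u_n(0)\|_\phi\to0$.
- $F_{u_n}\le A$ for $r\le n$.
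- For each $\delta$ and all large $n$, the measure bound (5.5) holds for $F_{u_n}$, with $r<\alpha_\delta n$, at every $s\in[-4,0]$.

**Step 3: the limit.** Integrating (3.1), centred at an arbitrary point $z$, gives
$$\sup_s\int_{B(z,1)}|u_n|^2+\int_{-4}^0\!\int_{B(z,1)}\big(|\nabla u_n|^2+|u_n|^4+|p_n|^2\big)\le C(A). \tag{5.6}$$
Thus $\partial_su_n$ is bounded in $L^2(-4,0;H^{-1}(B(0,R)))$ for every $R$. By the Aubin–Lions and Arzelà–Ascoli theorems, a subsequence satisfies, for every $R$,

- $u_n\to U$ in $L^3(B(0,R)\times(-4,0))$;
- $p_n\rightharpoonup P$ in $L^2(B(0,R)\times(-4,0))$;
- $u_n\to U$ in $C([-4,0];H^{-1}(B(0,R)))$.

In particular, $u_n(s)\rightharpoonup U(s)$ in $L^2_{\rm loc}$ for every $s$. The pair $(U,P)$ is a suitable weak solution satisfying (5.6), and $U(0)=0$. By (S), for every $s\in[-4,0]$ and $\delta\in(0,1)$,
$$F_U(\cdot,\cdot,s)\le A,\qquad \mu\{F_U(\cdot,\cdot,s)>\delta\}\le D_\delta. \tag{5.7}$$

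The disjoint-box argument, now with radius $1$ and centres tending to infinity, shows that $F_U(z,1,s)\to0$ as $|z|\to\infty$ for each $s$. By dominated convergence, $\int_{-4}^0\int_{B(z,1)}|U|^2\to0$. Interpolating with the $L^4$ bound in (5.6), we obtain
$$\int_{-4}^0\!\int_{B(z,1)}|U|^3\to0\qquad(|z|\to\infty). \tag{5.8}$$

**Step 4: the limit vanishes.** This step follows [ESS]. By (5.6), (5.8) and (E), there is $R$ such that $U$ and each of its spatial derivatives are bounded and continuous on $\{|y|\ge R\}\times[-2,0]$. There the vorticity $\omega=\operatorname{curl}U$ satisfies (5.1), and $\omega(\cdot,0)=0$. By (B),
$$\omega=0\quad\text{on }\{y_3>R\}\times(-2,0).$$

By (P), for almost every $s_0\in(-2,0)$ the slice $\mathbb R^3\times\{s_0\}$ contains no singular point. Fix such an $s_0$ and a point $y_0$ in the half-space $\{y_3>R\}$. For any $R'$, the hypotheses of (U) hold on $B(y_0,R')\times(s_1,s_0)$ when $s_1$ is close enough to $s_0$. Hence $\omega(\cdot,s_0)=0$ on $\mathbb R^3$.

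The field $U(s_0)$ is therefore harmonic. The mean value property and (5.7) give $|U(y,s_0)|\le A^{1/2}/r$ for every $r>0$. Thus $U=0$ almost everywhere on $\mathbb R^3\times(-2,0)$.

**Step 5: contradiction.** We now have $u_n\to0$ in $L^3(Q_1)$, while $p_n$ is bounded in $L^{3/2}(Q_1)$. By (E), $u_n$ is bounded in $Q_\vartheta$ for large $n$. This contradicts Step 2 and proves Theorem 1. ∎

**Proof of Corollary 2.** Let $t_0$ be a time at which $u(t_0)\in H^1$ and from which the energy inequality holds. We may take $t_0=0$ in the first case, and arbitrarily small $t_0>0$ in the second. By weak–strong uniqueness, $u$ agrees with the strong solution issuing from $u(t_0)$ for as long as both exist. By Theorem 1, that solution cannot blow up at any time $T^*\le T$. Smoothness and the uniqueness statement follow. ∎

## 6. The pressure norm does not control the velocity norms

Fix a nonzero $\chi\in C_c^\infty(B(0,1))$. For $0<\sigma\le1$, consider the divergence-free field
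$$v_\sigma(x)=(-\sigma\partial_3\chi,\ 0,\ \partial_1\chi)(x_1,x_2,\sigma x_3).$$
Its pressure satisfies $-\Delta p_\sigma=\sigma^2\Sigma(x_1,x_2,\sigma x_3)$, where $\Sigma\in C_c^\infty(B(0,1))$ does not depend on $\sigma$. This source has $L^1$ norm $O(\sigma)$ and is supported in $B(0,1/\sigma)$. Hence
$$\|p_\sigma\|_{L^{3/2}(B(0,2/\sigma))}\le C\sigma\,\big\||x|^{-1}\big\|_{L^{3/2}(B(0,3/\sigma))}\le C .$$
For $|x|\ge2/\sigma$ we have $|p_\sigma(x)|\le C\|v_\sigma\|_2^2|x|^{-3}\le C\sigma^{-1}|x|^{-3}$. Therefore $\sup_\sigma\|p_\sigma\|_{3/2}<\infty$.

On the other hand, for $3<b<\infty$,
$$\sigma^{1/b}\|e^\Delta v_\sigma\|_b\to\|e^{\partial_1^2+\partial_2^2}\partial_1\chi\|_b>0\qquad(\sigma\to0).$$
So $v_\sigma$ is unbounded in every critical space $\dot B^{-1+3/b}_{b,\infty}$ with $3<b<\infty$, and hence in $L^3$ and every $L^{3,q}$. Theorem 1 therefore does not reduce to the velocity criteria of Section 1 by a fixed-time estimate.

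## References

- [A] D. Albritton, Blow-up criteria for the Navier–Stokes equations in non-endpoint critical Besov spaces, *Anal. PDE* 11 (2018).
- [BG] L. Berselli, G. Galdi, Regularity criteria involving the pressure for the weak solutions to the Navier–Stokes equations, *Proc. Amer. Math. Soc.* 130 (2002).
- [BW] T. Barker, W. Wang, Estimates of the singular set for the Navier–Stokes equations with supercritical assumptions on the pressure, *J. Differential Equations* (2023).
- [CKN] L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 35 (1982).
- [CL] D. Chae, J. Lee, Regularity criterion in terms of pressure for the Navier–Stokes equations, *Nonlinear Anal.* 46 (2001).
- [DD] H. Dong, D. Du, The Navier–Stokes equations in the critical Lebesgue space, *Comm. Math. Phys.* 292 (2009).
- [ESS] L. Escauriaza, G. Seregin, V. Šverák, $L_{3,\infty}$-solutions of Navier–Stokes equations and backward uniqueness, *Russian Math. Surveys* 58 (2003).
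- [GKP] I. Gallagher, G. Koch, F. Planchon, Blow-up of critical Besov norms at a potential Navier–Stokes singularity, *Comm. Math. Phys.* 343 (2016).
- [JWW] X. Ji, Y. Wang, W. Wei, New regularity criteria based on pressure or gradient of velocity in Lorentz spaces for the 3D Navier–Stokes equations, *J. Math. Fluid Mech.* 22 (2020).
- [P] N. C. Phuc, The Navier–Stokes equations in nonendpoint borderline Lorentz spaces, *J. Math. Fluid Mech.* 17 (2015).
- [S] G. Seregin, A certain necessary condition of potential blow up for Navier–Stokes equations, *Comm. Math. Phys.* 312 (2012).
- [Se] J. Serrin, On the interior regularity of weak solutions of the Navier–Stokes equations, *Arch. Ration. Mech. Anal.* 9 (1962).
- [SS] G. Seregin, V. Šverák, Navier–Stokes equations with lower bounds on the pressure, *Arch. Ration. Mech. Anal.* 163 (2002).
- [St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
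- [T] T. Tao, Quantitative bounds for critically bounded solutions to the Navier–Stokes equations, *Proc. Sympos. Pure Math.* 104 (2021).
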